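\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathsf M}
\newcommand{\Ct}{\mathsf C}
\newcommand{\Ns}{\mathsf N}
\newcommand{\As}{\mathsf A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\av}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Zygmund's conjecture and sharp Tauberian constants]{Zygmund's conjecture and the sharp Tauberian constants of bases of rectangles}
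\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi$ be a positive function of $n-1$ positive variables, nondecreasing in each of them, and let $\M$ be the maximal operator associated with the axis-parallel rectangles in $\R^n$ of sidelengths $t_1,\ldots,t_{n-1},\phi(t_1,\ldots,t_{n-1})$. We prove that $\M$ is of weak type $L(\log L)^{n-2}$ and that its sharp Tauberian constant satisfies
\[
\Ct(\alpha)\eqsim_n \alpha^{-1}\big(1+\log(1/\alpha)\big)^{n-2},\qquad 0<\alpha<1.
\]
This settles, in every dimension, the form of Zygmund's conjecture that C\'ordoba proved for $n=3$. The argument applies to every translation invariant basis of axis-parallel rectangles. It identifies the $L^p$ norm of the maximal operator with an explicit combinatorial quantity, up to a dimensional constant and uniformly as $p\to1^+$. The weak type estimates persist when Lebesgue measure is replaced by a strong Muckenhoupt weight.
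\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of the level sets of maximal operators built from rectangles. All rectangles have sides parallel to the axes, and a \emph{basis} is a nonempty collection $\cB$ of open rectangles in $\R^n$. With it one associates the maximal operator
\[
\M_\cB f(x)\coloneqq\sup_{x\in R\in\cB}\frac1{|R|}\int_R|f|
\]
and the \emph{sharp Tauberian constant}
\[
\Ct_\cB(\alpha)\coloneqq\sup_{0<|E|<\infty}|E|^{-1}\big|\{\M_\cB\chi_E>\alpha\}\big|,\qquad 0<\alpha<1.
\]
The behavior of such constants as $\alpha\to1^-$ is the subject of the Solyanik estimates, introduced in \cite{Sol} and developed for weights by Hagelstein and Parissis in \cite{HP1,HP2}. We study the opposite end, $\alpha\to0^+$. There the halo function $u\mapsto\Ct_\cB(1/u)$ is tied to the question of which integrals the basis differentiates; see \cite{Guz,Hag}. The basic problem is whether a basis described by $k$ parameters satisfies
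\begin{equation}\label{e.k}
\big|\{\M_\cB f>\lambda\}\big|\lesssim\int_{\R^n}\frac{|f|}{\lambda}\Big(1+\log^+\frac{|f|}{\lambda}\Big)^{k-1},\qquad\lambda>0.
\end{equation}

For cubes, where $k=1$, this is the Hardy--Littlewood theorem. For the basis of all rectangles, where $k=n$, it goes back to Jessen, Marcinkiewicz and Zygmund \cite{JMZ}, and a geometric proof was given by C\'ordoba and Fefferman \cite{CF}. Zygmund \cite{Zyg} treated rectangles with several equal sides. He conjectured that \eqref{e.k} holds whenever the sidelengths are functions of $k$ parameters, nondecreasing in each. Soria \cite{Sor} disproved the conjecture in this generality, and Rey \cite{Rey1} gave further counterexamples. These examples do not touch the case in which the parameters are themselves $n-1$ of the sidelengths. C\'ordoba \cite{Cor} proved that case in $\R^3$.

\subsection{Zygmund bases}
Let $\phi:(0,\infty)^{n-1}\to(0,\infty)$ be nondecreasing in each variable. The \emph{Zygmund basis} determined by $\phi$ consists of all open rectangles with sidelengths
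\[
t_1,\ \ldots,\ t_{n-1},\ \phi(t_1,\ldots,t_{n-1}).
\]
Our main result extends C\'ordoba's theorem to all dimensions.

\begin{theorem}\label{t.zyg}
Let $n\ge2$ and let $\cB$ be a Zygmund basis in $\R^n$. Then
\[
\big|\{\M_\cB f>\lambda\}\big|\le C_n\int_{\R^n}\frac{|f|}{\lambda}\Big(1+\log^+\frac{|f|}{\lambda}\Big)^{n-2},\qquad\lambda>0.
\]
Moreover $\Ct_\cB(\alpha)\eqsim_n\alpha^{-1}(1+\log(1/\alpha))^{n-2}$ for $0<\alpha<1$.
\end{theorem}

The constants do not depend on $\phi$, and the second assertion shows that the exponent $n-2$ is optimal for every $\phi$. By the usual density argument, a Zygmund basis containing rectangles of arbitrarily small diameter differentiates the integral of every function which is locally in $L(\log L)^{n-2}$.

The problem in dimensions $n\ge4$ has motivated a good deal of work. We mention the covering lemma of Fefferman and Pipher \cite{FP}, the partial solutions of Stokolos \cite{St2}, and Rey's recent approach through antichains \cite{Rey2}. To our knowledge the estimate of Theorem~\ref{t.zyg} was not known even for $n=4$ and $\phi=t_1t_2t_3$.

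\subsection{Arbitrary bases of rectangles}
The monotonicity of $\phi$ enters the proof only through a short counting argument. The rest applies to any basis. To state the outcome, define the \emph{shape} of a rectangle $R$ with sidelengths $t_1,\ldots,t_n$ to be
\[
\sigma(R)\coloneqq\big(\lceil\log_2t_1\rceil,\ldots,\lceil\log_2t_n\rceil\big)\in\Z^n.
\]
We order $\Z^n$ coordinatewise. An \emph{antichain} is a set in which no two distinct elements are comparable.

\begin{definition}
A \emph{grid of order $N$} is a map $\gamma:\Z^n\to\{1,\ldots,N\}^n$ of the form $\gamma(a)=(\gamma_1(a_1),\ldots,\gamma_n(a_n))$ with each $\gamma_i$ nondecreasing. We call $\gamma(a)$ the \emph{cell} of $a$. For nonempty $\Sigma\subseteq\Z^n$ and real $t\ge1$ we set
\begin{align*}
\Ns_\Sigma(t)&\coloneqq\max_\gamma\#\gamma(\Sigma),\\
\As_\Sigma(t)&\coloneqq\max_\gamma\,\max\{\#V:\ V\subseteq\gamma(\Sigma)\text{ is an antichain}\},
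\end{align*}
where $\gamma$ ranges over the grids of order $\lceil t\rceil$.
\end{definition}

Thus we cut each axis of scales into $\lceil t\rceil$ intervals, as we please, and count the cells that the shapes visit.

\begin{theorem}\label{t.general}
Let $\cB$ be a translation invariant basis in $\R^n$ and let $\Sigma$ be the set of shapes of its rectangles. The following hold with constants depending only on $n$.
\begin{itemize}
\item[(i)] For all $\lambda>0$,
\[
\big|\{\M_\cB f>\lambda\}\big|\lesssim\int_{\R^n}\frac{|f|}{\lambda}\,\As_\Sigma\Big(1+\log^+\frac{|f|}{\lambda}\Big).
\]
For $0<\alpha<1$ and $L\coloneqq1+\log(1/\alpha)$,
\[
\frac{\Ns_\Sigma(L)}{\alpha L}\lesssim\Ct_\cB(\alpha)\lesssim\frac{\As_\Sigma(L)}{\alpha}.
\]
\item[(ii)] We have
\[
\int_{\R^n}(\M_\cB f-1)_+\lesssim\int_{\R^n}|f|\,\Ns_\Sigma(1+\log^+|f|).
\]
For every $u\ge2^{2n+1}$ there is a set $E$ of positive finite measure such that the reverse inequality holds for $f=u\chi_E$.
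\item[(iii)] For $1<p\le2$ and $p'=p/(p-1)$,
\[
\|\M_\cB\|_{L^p\to L^p}\eqsim\Ns_\Sigma(p').
\]
\end{itemize}
\end{theorem}

Parts (ii) and (iii) determine the strong type behavior near $L^1$ of every such basis. Part (i) is sharp when $\As_\Sigma(t)\eqsim\Ns_\Sigma(t)/t$, as happens for Zygmund bases. In general its two bounds differ by at most the factor $L$, and we do not determine the exact order of $\Ct_\cB$ for every basis. The lower bounds come from products of Rademacher type sets, of the kind used by Stokolos \cite{St1,St2}. The new point is that, for the strong type inequalities, no other function does essentially better. In \S\ref{s.strong} we apply the method to algebraic families and to antichains of dyadic rectangles.

\subsection{Maximal operators with respect to weights}
Let $A_\infty^*$ be the class of strong Muckenhoupt weights, recalled in \S\ref{s.overlap}. For $w\in A_\infty^*$ put
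\[
\M_{\cB,w}f(x)\coloneqq\sup_{x\in R\in\cB}\frac1{w(R)}\int_R|f|w.
\]

\begin{theorem}\label{t.weights}
Let $w\in A_\infty^*$ and let $\cB$ be a basis whose set of shapes is $\Sigma$. Then, for all $\lambda>0$,
\[
w\big(\{\M_{\cB,w}f>\lambda\}\big)\le C_{w,n}\int_{\R^n}\frac{|f|}{\lambda}\,\As_\Sigma\Big(1+\log^+\frac{|f|}{\lambda}\Big)\,w.
\]
In particular, for a Zygmund basis, $\M_{\cB,w}$ is of weak type $L(\log L)^{n-2}$ with respect to $w$.
\end{theorem}

For the basis of all rectangles this is a theorem of Jawerth and Torchinsky \cite{JT}, which refines earlier work of Fefferman \cite{Fef}.

The proofs begin, as in \cite{CF}, by selecting rectangles which are almost disjoint. The difficulty is to control their overlap where $f$ is large. We let $f$ decide which scales should be distinguished. On each of the $n$ coordinate lines through a point $y$, the dyadic averages of $f$ change substantially only about $\log f(y)$ times. This attaches a grid to $y$. We then show that, at most points, the selected rectangles through $y$ lie in distinct, and even incomparable, cells of this grid.

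After fixing notation in \S\ref{s.not}, we carry out this argument in \S\ref{s.overlap}. The weak type estimates, and with them Theorem~\ref{t.weights}, are deduced in \S\ref{s.weak}. In \S\ref{s.strong} we prove the strong type estimates and all lower bounds, completing the proofs of Theorems~\ref{t.zyg} and~\ref{t.general}.

\section{Notation}\label{s.not}
The constants $c,C$, and those implicit in $\lesssim$ and $\eqsim$, depend only on $n$ and, when a weight is present, on $w$. Any further dependence is shown by a subscript. We write $R=R_1\times\cdots\times R_n$ for a rectangle and $cR$ for its concentric dilate. A dyadic rectangle is a product of half-open dyadic intervals. There are countably many of them, so we may ignore their boundaries. The strong maximal operator, taken over all rectangles with respect to Lebesgue measure, is denoted by $\M_S$.

Given a weight $w$, we write $\av{f}_R\coloneqq w(R)^{-1}\int_Rfw$. A \emph{line} is always parallel to a coordinate axis and is identified with $\R$ by means of that coordinate. The line through $y$ in the $i$-th direction is $\ell_i(y)$. On a line $\ell$ we let $w_\ell$ be the measure with density $w|_\ell$, and $\av{g}_{I,\ell}$ is the $w_\ell$-average of $g$ over an interval $I\subset\ell$. A reader interested only in Lebesgue measure may take $w\equiv1$ throughout.

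\section{An overlap estimate for dyadic rectangles}\label{s.overlap}
It costs nothing to work with an arbitrary nonempty collection $\cR$ of dyadic rectangles. For $y\in\bigcup\cR$ let $\Sigma(y)\coloneqq\{\sigma(R):y\in R\in\cR\}$, and put
\[
\Ns_\cR(t)\coloneqq\sup_y\Ns_{\Sigma(y)}(t),\qquad\As_\cR(t)\coloneqq\sup_y\As_{\Sigma(y)}(t).
\]
If $\cR$ consists of all dyadic rectangles with shapes in $\Sigma$, these are $\Ns_\Sigma$ and $\As_\Sigma$. Both functions are nondecreasing and equal to $1$ at $t=1$. They also grow regularly.

\begin{lemma}\label{l.regular}
Let $F$ be $\Ns_\cR$ or $\As_\cR$. Then $F(mt)\le m^nF(t)$ for all $t\ge1$ and all positive integers $m$.
\end{lemma}

\begin{proof}
Since $\lceil mt\rceil\le m\lceil t\rceil$ we may assume that $t=N$ is an integer. Let $\gamma$ be a grid of order $mN$ and let $V\subseteq\gamma(\Sigma(y))$. Put $\pi(v)\coloneqq(\lceil v_1/m\rceil,\ldots,\lceil v_n/m\rceil)$, so that $\pi\circ\gamma$ is a grid of order $N$. Split $V$ into at most $m^n$ classes according to the residues of the coordinates modulo $m$. Within a class we have $u\le v$ if and only if $\pi(u)\le\pi(v)$. Hence $\pi$ is injective on each class and carries antichains contained in it to antichains.
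\end{proof}

\subsection{Strong Muckenhoupt weights}
The class $A_p^*$ is defined by imposing the Muckenhoupt $A_p$ condition on all rectangles, and $A_\infty^*\coloneqq\bigcup_{1<p<\infty}A_p^*$. We need two classical facts; see \cite[\S IV.6]{GR} and \cite{HP2}. If $w\in A_p^*$ then $\M_S$ is bounded on $L^p(w)$, and the restrictions of $w$ to almost all lines are one-dimensional $A_p$ weights with uniformly bounded constants.

The first fact gives the Tauberian condition
\begin{equation}\label{e.taub}
w\big(\{\M_S\chi_E\ge\alpha\}\big)\lesssim_\alpha w(E),\qquad0<\alpha<1.
\end{equation}
In particular $w(5R)\lesssim w(R)$ for every rectangle $R$. The second fact and the reverse H\"older inequality provide $\delta\in(0,1)$ such that, on almost every line $\ell$, for all intervals $I$ and measurable $X\subseteq I$,
\begin{equation}\label{e.line}
|X|\le\delta|I|\quad\Longrightarrow\quad w_\ell(X)\le\frac1{8n}\,w_\ell(I).
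\end{equation}
For $w\equiv1$ we take $\delta=1/(8n)$. From now on $w\in A_\infty^*$ and $\delta$ are fixed, and
\[
\epsilon\coloneqq\delta^n.
\]

\subsection{Averages along lines}
Our first lemma is the key step. It says that a function cannot concentrate on a small union of rectangles unless the concentration is already visible along some line. The induction by slices resembles the one used for Solyanik estimates of the strong maximal operator in \cite{Sol,HP2}.

\begin{lemma}\label{l.lines}
Let $1\le m\le n$ and let $R\subset\R^m$ be a dyadic rectangle. Let $w>0$ be an integrable weight on $R$ satisfying \eqref{e.line} on almost every line, and let $0\le g\in L^1(R,w)$. Suppose that $\cP$ is a finite collection of dyadic subrectangles of $R$ with
\[
\Big|\bigcup_{P\in\cP}P\Big|\le\delta^m|R|.
\]
Let $G$ be the set of points $y$ for which there is $P\in\cP$ with $y\in P$ and
\begin{equation}\label{e.good}
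\av{g}_{P_i,\ell_i(y)}\le4\av{g}_{R_i,\ell_i(y)}\qquad\text{for all }i=1,\ldots,m.
\end{equation}
Then
\[
\int_Ggw\le\frac m{2n}\int_Rgw.
\]
\end{lemma}

\begin{proof}
We start with a one-dimensional observation. Let $\ell$ be a line in the $m$-th direction on which \eqref{e.line} holds, and let $X\subseteq R_m$ satisfy $|X|\le\delta|R_m|$. Let $Y$ be the union of the dyadic intervals $I\subseteq X$ with $\av{g}_{I,\ell}\le4\av{g}_{R_m,\ell}$. Summing over the maximal such intervals, which are disjoint, we get
\begin{equation}\label{e.oned}
\int_Yg\,dw_\ell\le4\av{g}_{R_m,\ell}\,w_\ell(X)\le\frac1{2n}\int_{R_m}g\,dw_\ell.
\end{equation}
With $X=\bigcup\cP$ this proves the case $m=1$.

Let $m>1$ and assume the lemma in dimension $m-1$. Write $R=R'\times R_m$ and $P=P'\times P_m$. For a dyadic interval $I\subseteq R_m$ set
\[
V(I)\coloneqq\bigcup\{P':\ P\in\cP,\ P_m\supseteq I\},
\]
so that $V(I)\times I\subseteq\bigcup\cP$. Call $I$ \emph{heavy} if $|V(I)|>\delta^{m-1}|R'|$, and let $X$ be the union of the heavy intervals. At every height $t\in X$ the section of $\bigcup\cP$ has measure greater than $\delta^{m-1}|R'|$. By Fubini's theorem, $|X|\le\delta|R_m|$.

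Let $G^1$ be the set of $y\in G$ for which the rectangle $P$ in \eqref{e.good} can be chosen with $P_m$ heavy, and let $G^2\coloneqq G\setminus G^1$. On almost every line in the $m$-th direction, $G^1$ is contained in the set $Y$ of \eqref{e.oned}. Hence
\[
\int_{G^1}gw\le\frac1{2n}\int_Rgw.
\]

To treat $G^2$, fix $t\in R_m$ and consider the rectangles $P\in\cP$ such that $t\in P_m$ and $P_m$ is not heavy. Let $\cP_t$ be the collection of their projections $P'$. If there are any such rectangles, their intervals $P_m$ are nested, and we let $I$ be the smallest. Then $\bigcup\cP_t\subseteq V(I)$. Since $I$ is not heavy,
\[
\Big|\bigcup\cP_t\Big|\le\delta^{m-1}|R'|.
\]
If $(y',t)\in G^2$, then $y'$ lies in some $P'\in\cP_t$ for which \eqref{e.good} holds with $i=1,\ldots,m-1$. These conditions involve only the restrictions of $g$ and $w$ to the slice at height $t$. For almost every $t$ the inductive hypothesis therefore applies on that slice. Integrating in $t$ gives
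\[
\int_{G^2}gw\le\frac{m-1}{2n}\int_Rgw,
\]
and the lemma follows.
\end{proof}

Next we count how often the averages along a line can change. This is a variant of the classical upcrossing estimates for positive martingales, see \cite{Dub}, and we include the proof.

Let $I$ be a dyadic interval, let $\nu$ be a finite measure on $I$ with positive density, and let $g\ge1$ be $\nu$-integrable. Averages are taken with respect to $\nu$. We define \emph{stopping intervals} recursively. The interval $I$ is one. If $J$ is one, then so are its \emph{children}, the maximal dyadic intervals $J'\subset J$ with
\[
\av{g}_{J'}\ge2\av{g}_J\qquad\text{or}\qquad\av{g}_{J'}\le\tfrac12\av{g}_J.
\]

\begin{lemma}\label{l.stop}
Let $\kappa(t)$ be the number of stopping intervals containing $t$, and let $\rho\coloneqq3/(2\sqrt2)>1$.
\begin{itemize}
\item[(i)] If two dyadic intervals $K,K'\subseteq I$ are contained in exactly the same stopping intervals, then $\av{g}_{K'}\le4\av{g}_K$.
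\item[(ii)] We have $\int_Ig^{1/2}\rho^{\kappa-1}\,d\nu\le\int_Ig\,d\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
In (i), let $J$ be the smallest stopping interval containing $K$ and $K'$. Neither interval lies in a child of $J$, so both averages are between $\av{g}_J/2$ and $2\av{g}_J$.

For (ii), let $\kappa_{J,r}(t)$ be the minimum of $r$ and the number of stopping intervals $J'\subsetneq J$ containing $t$. We claim that
\begin{equation}\label{e.super}
\int_Jg^{1/2}\rho^{\kappa_{J,r}}\,d\nu\le\av{g}_J^{1/2}\,\nu(J)
\end{equation}
for every stopping interval $J$ and every $r\ge0$. For $r=0$ this is the Cauchy--Schwarz inequality. Assume it for $r$ and put $a\coloneqq\av{g}_J$. The left side of \eqref{e.super} for $r+1$ is at most
\[
\sum_{J'}\rho\av{g}_{J'}^{1/2}\nu(J')+\int_{J\setminus\bigcup J'}g^{1/2}\,d\nu,
\]
where $J'$ runs over the children of $J$. The function $(x+a)/(2\sqrt a)$ is at least $\sqrt x$ for all $x\ge0$. It is at least $\rho\sqrt x$ when $x\ge2a$ or $x\le a/2$. So the last display is at most
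\[
\frac1{2\sqrt a}\int_J(g+a)\,d\nu=\sqrt a\,\nu(J),
\]
which proves the claim. Now take $J=I$, let $r\to\infty$, and use $\av{g}_I^{1/2}\le\av{g}_I$.
\end{proof}

\subsection{The overlap estimate}
All our upper bounds come from the following proposition.

\begin{proposition}\label{p.overlap}
Let $0\le f\in L^1_{\mathrm{loc}}(w)$, let $\lambda>0$, and let $R^1,\ldots,R^s\in\cR$ satisfy $\av{f}_{R^j}>\lambda$. Assume one of the following:
\begin{itemize}
\item[(a)] $|R^j\cap\bigcup_{k<j}R^k|\le\epsilon|R^j|$ for all $j$, and $F=\Ns_\cR$;
\item[(b)] $|R^j\cap\bigcup_{k\ne j}R^k|\le\epsilon|R^j|$ for all $j$, and $F=\As_\cR$.
\end{itemize}
Then
\[
\sum_{j=1}^s\int_{R^j}fw\lesssim\int_{\{f>c\lambda\}}f\,F\Big(1+\log^+\frac f\lambda\Big)\,w.
\]
\end{proposition}

\begin{proof}
Let $\Omega\coloneqq\bigcup_jR^j$. We first show that there is a constant $C_0\ge1$ such that every $g\ge1$ in $L^1(\Omega,w)$ satisfies
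\begin{equation}\label{e.g}
\sum_j\int_{R^j}gw\le C_0\int_\Omega g\,F(1+\log g)\,w.
\end{equation}

We begin by attaching a grid to almost every point of $\Omega$. On a line $\ell$ the nonempty sets $R^j\cap\ell$ are dyadic intervals, and the maximal ones partition $\Omega\cap\ell$. For almost every $\ell$ we construct stopping intervals in each of these maximal intervals, using $g|_\ell$ and $\nu=w_\ell$. For $y\in\Omega$ let $N_i(y)$ be the number of stopping intervals on $\ell_i(y)$ containing $y$, and let $N(y)\coloneqq\max_iN_i(y)$. These functions are measurable, being defined by countably many inequalities between line averages. Lemma~\ref{l.stop}(ii) and Fubini's theorem give
\begin{equation}\label{e.exp}
\int_\Omega g^{1/2}\rho^Nw\le n\rho\int_\Omega gw.
\end{equation}
In particular $N(y)<\infty$ almost everywhere.

Discard the largest stopping interval on $\ell_i(y)$ containing $y$. Let $\gamma_i^y(a)$ be $1$ plus the number of the remaining ones that contain $y$ and have length less than $2^a$. Then $\gamma^y=(\gamma^y_1,\ldots,\gamma^y_n)$ is a grid of order $N(y)$. For $y\in R^j$ write
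\[
v^j(y)\coloneqq\gamma^y(\sigma(R^j)).
\]
If $y\in R^j\cap R^k$ and $v^j_i(y)=v^k_i(y)$, then $R^j_i$ and $R^k_i$ lie in the same stopping intervals on $\ell_i(y)$. By Lemma~\ref{l.stop}(i),
\begin{equation}\label{e.same}
\av{g}_{R^k_i,\ell_i(y)}\le4\av{g}_{R^j_i,\ell_i(y)}.
\end{equation}

Now fix $j$. Call an index $k$ a \emph{rival} of $j$ if $k<j$ in case (a), and if $k\ne j$ in case (b). Let
\[
G^j\coloneqq\{y\in R^j:\ y\in R^k\text{ and }v^k(y)\ge v^j(y)\text{ for some rival }k\}.
\]
Let $\cP$ consist of the nonempty intersections $R^j\cap R^k$ with $k$ a rival of $j$. These are dyadic rectangles, and by hypothesis $|\bigcup\cP|\le\delta^n|R^j|$.

Let $y\in G^j$, let $k$ be a corresponding rival, and put $P\coloneqq R^j\cap R^k$. We check \eqref{e.good} with $R=R^j$. If $R^k_i\supseteq R^j_i$, then $P_i=R^j_i$ and there is nothing to prove. Otherwise $P_i=R^k_i\subsetneq R^j_i$. The monotonicity of $\gamma^y_i$ then gives $v_i^k(y)\le v_i^j(y)$, so these two numbers are equal and \eqref{e.same} applies. Thus Lemma~\ref{l.lines}, with $m=n$, yields
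\[
\int_{G^j}gw\le\frac12\int_{R^j}gw.
\]

Fix $y$ and consider the indices $j$ with $y\in R^j\setminus G^j$. Their cells $v^j(y)$ belong to $\gamma^y(\Sigma(y))$. In case (a) these cells are distinct. In case (b) they are distinct and pairwise incomparable. In either case there are at most $F(N(y))$ such indices, and therefore
\begin{equation}\label{e.count}
\sum_j\int_{R^j}gw\le2\sum_j\int_{R^j\setminus G^j}gw\le2\int_\Omega g\,F(N)\,w.
\end{equation}
Where $\rho^N\le g$ we have $N\lesssim1+\log g$, so $F(N)\lesssim F(1+\log g)$ by Lemma~\ref{l.regular}. Where $\rho^N>g$ we have
\[
gF(N)\le g^{1/2}\rho^{N/2}N^n\lesssim g^{1/2}\rho^N.
\]
Inserting these two bounds in \eqref{e.count}, and using \eqref{e.exp} and $F\ge1$, we obtain \eqref{e.g}.

To finish, multiply $f$ and $\lambda$ by the same constant so that $\lambda=2C_0$, and take $g\coloneqq\max(f,1)$. Since $F(1)=1$, estimate \eqref{e.g} gives
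\[
\sum_j\int_{R^j}fw\le C_0w(\Omega)+C_0\int_{\{f>1\}}f\,F(1+\log f)\,w.
\]
As $\av{f}_{R^j}>2C_0$, the term $C_0w(\Omega)$ is at most half of the left side, which is finite. Absorbing it and applying Lemma~\ref{l.regular} once more, we get the proposition with $c=1/(2C_0)$.
\end{proof}

\section{Weak type estimates}\label{s.weak}
We first pass to a dyadic model. The operators $\M_\cR$ and $\M_{\cR,w}$ are defined for a collection of dyadic rectangles just as for a basis.

\begin{lemma}\label{l.dyadic}
Let $\cB$ be a basis with set of shapes $\Sigma$, and let $\cR$ consist of all dyadic rectangles with shapes in $\Sigma$. Then
\begin{equation}\label{e.dy1}
w\big(\{\M_{\cB,w}f>\lambda\}\big)\lesssim w\big(\{\M_{\cR,w}f>c\lambda\}\big).
\end{equation}
If $\cB$ is translation invariant, then also
\begin{equation}\label{e.dy2}
\big|\{\M_\cR f>\lambda\}\big|\lesssim\big|\{\M_\cB f>2^{-n}\lambda\}\big|.
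\end{equation}
\end{lemma}

\begin{proof}
We may assume $f\ge0$. Let $B\in\cB$ with $\av{f}_B>\lambda$. At most $2^n$ dyadic rectangles of shape $\sigma(B)$ meet $B$. One of them, $R$, carries at least $2^{-n}$ of $\int_Bfw$. We have $B\subseteq3R$ and $R\subseteq5B$, so $w(R)\lesssim w(B)$ and $\av{f}_R>c\lambda$. With $E\coloneqq\{\M_{\cR,w}f>c\lambda\}$ it follows that $\M_S\chi_E\ge3^{-n}$ on $B$. Now \eqref{e.taub} gives \eqref{e.dy1}.

For \eqref{e.dy2}, let $R\in\cR$ have Lebesgue average greater than $\lambda$. Choose a rectangle of $\cB$ with the same shape. Each of its sides is longer than half of the corresponding side of $R$, and no longer than that side. Its translates placed in the $2^n$ corners of $R$ therefore lie in $R$ and cover $R$ up to a null set. One of them has average greater than $2^{-n}\lambda$. With $E\coloneqq\{\M_\cB f>2^{-n}\lambda\}$ we get $\M_S\chi_E\ge2^{-n}$ almost everywhere on $R$, and we apply \eqref{e.taub} again.
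\end{proof}

\begin{proof}[Proof of the estimate in Theorem~\ref{t.weights}]
We may assume that $f\ge0$ and that the right side is finite. By \eqref{e.dy1} and Lemma~\ref{l.regular} it suffices to prove the estimate for $\M_{\cR,w}$. By monotone convergence it is enough to bound $w(\bigcup\cR_0)$, where $\cR_0\subseteq\cR$ is finite and $\av{f}_R>\lambda$ for all $R\in\cR_0$.

We use a two-sided form of the selection in \cite{CF}. Among all subcollections $\cS\subseteq\cR_0$ choose one which maximizes
\[
\Big|\bigcup_{R\in\cS}R\Big|-(1-\epsilon)\sum_{R\in\cS}|R|,
\]
and let $\Omega\coloneqq\bigcup\cS$. Removing a rectangle $R$ from $\cS$ does not increase this quantity. Hence the part of $R$ not covered by the other members of $\cS$ has measure at least $(1-\epsilon)|R|$. This is hypothesis (b) of Proposition~\ref{p.overlap}.

Adding a rectangle to $\cS$ does not increase the quantity either. Hence $|R\cap\Omega|\ge\epsilon|R|$ for every $R\in\cR_0$. By \eqref{e.taub} and Proposition~\ref{p.overlap},
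\[
w\Big(\bigcup\cR_0\Big)\lesssim w(\Omega)\le\frac1\lambda\sum_{R\in\cS}\int_Rfw\lesssim\int\frac f\lambda\,\As_\Sigma\Big(1+\log^+\frac f\lambda\Big)\,w.\qedhere
\]
\end{proof}

Taking $w\equiv1$, and then $f=\chi_E$, proves both upper bounds in Theorem~\ref{t.general}(i). It remains to count cells for a Zygmund basis.

\begin{lemma}\label{l.zyg}
If $\Sigma$ is the set of shapes of a Zygmund basis in $\R^n$, then for every positive integer $N$,
\[
\As_\Sigma(N)\le(n-1)N^{n-2}\qquad\text{and}\qquad\Ns_\Sigma(N)\ge N^{n-1}.
\]
\end{lemma}

\begin{proof}
Let $V\subseteq\gamma(\Sigma)$ be an antichain, where $\gamma$ has order $N$. Write $u'$ for the first $n-1$ coordinates of $u$. Let $u,v\in V$ be distinct, and suppose that $v'-u'=r(1,\ldots,1)$ for some integer $r\ge0$.

If $r=0$, then $u$ and $v$ differ only in the last coordinate, so they are comparable. If $r>0$, take rectangles of the basis, with parameters $t$ and $\tilde t$, whose shapes have cells $u$ and $v$. Then $t_i<\tilde t_i$ for all $i\le n-1$. Hence $\phi(t)\le\phi(\tilde t)$ and $u_n\le v_n$, so $u$ and $v$ are again comparable.

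Both cases are impossible. Thus $\#V$ is at most the number of diagonals of $\{1,\ldots,N\}^{n-1}$ in the direction $(1,\ldots,1)$, which is
\[
N^{n-1}-(N-1)^{n-1}\le(n-1)N^{n-2}.
\]
The second estimate holds because the first $n-1$ coordinates of the shapes take all values in $\Z^{n-1}$.
\end{proof}

This completes the proof of Theorem~\ref{t.weights} and proves the upper bounds in Theorem~\ref{t.zyg}. The lemma also shows that the lower bound in Theorem~\ref{t.zyg} follows from the one in Theorem~\ref{t.general}(i), which is proved below.

\section{Strong type estimates and related questions}\label{s.strong}
In this section $w\equiv1$.

\subsection{Upper bounds}
Here we use case (a) of Proposition~\ref{p.overlap}, with one selection serving all levels.

\begin{proposition}\label{p.strong}
Let $\cR$ be any nonempty collection of dyadic rectangles. Then
\begin{equation}\label{e.L1}
\int(\M_\cR f-\lambda)_+\lesssim\int_{\{|f|>c\lambda\}}|f|\,\Ns_\cR\Big(1+\log^+\frac{|f|}\lambda\Big),\qquad\lambda>0,
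\end{equation}
and $\|\M_\cR\|_{L^p\to L^p}\lesssim\Ns_\cR(p')$ for $1<p\le2$.
\end{proposition}

\begin{proof}
We may assume that $f\ge0$ is locally integrable and, by monotone convergence, that $\cR$ is finite. List $\cR$ in order of nonincreasing averages $\av{f}_R$. Select a rectangle if at most $\epsilon$ of its measure is covered by those selected before it. Let $\cS$ be the selected family, and let $\Omega_t$ be the union of the $R\in\cS$ with $\av{f}_R>t$.

Every $R\in\cR$ with $\av{f}_R>t$ satisfies $|R\cap\Omega_t|\ge\epsilon|R|$. Hence $|\{\M_\cR f>t\}|\lesssim|\Omega_t|$ by \eqref{e.taub}. Integrating over $t>\lambda$ gives
\[
\int(\M_\cR f-\lambda)_+\lesssim\sum_{R\in\cS,\ \av{f}_R>\lambda}\ \int_Rf.
\]
The rectangles in this sum satisfy hypothesis (a) of Proposition~\ref{p.overlap}, and \eqref{e.L1} follows.

Next we use the identity $x^p=p(p-1)\int_0^\infty\lambda^{p-2}(x-\lambda)_+\,d\lambda$. Together with \eqref{e.L1} it gives
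\[
\int(\M_\cR f)^p\lesssim\int f(y)\bigg[(p-1)\int_0^{f(y)/c}\lambda^{p-2}\,\Ns_\cR\Big(1+\log^+\frac{f(y)}\lambda\Big)\,d\lambda\bigg]dy.
\]
The range $\lambda\ge f(y)$ contributes $\lesssim f(y)^{p-1}$ to the bracket. In the remaining range substitute $\lambda=f(y)e^{-s/(p-1)}$. Since $1+s/(p-1)\le\lceil1+s\rceil p'$, Lemma~\ref{l.regular} bounds the contribution by
\[
f(y)^{p-1}\,\Ns_\cR(p')\int_0^\infty e^{-s}(2+s)^n\,ds.
\]
Thus $\|\M_\cR f\|_p^p\lesssim\Ns_\cR(p')\|f\|_p^p$. This suffices because $\Ns_\cR\ge1$.
\end{proof}

With \eqref{e.dy1} and Lemma~\ref{l.regular}, this proves the upper bounds in parts (ii) and (iii) of Theorem~\ref{t.general}.

\subsection{Lower bounds}
Let $\cB$ be translation invariant, with $\Sigma$ and $\cR$ as in Lemma~\ref{l.dyadic}. One family of examples gives all three lower bounds.

\begin{lemma}\label{l.example}
For every positive integer $N$ there are a set $E$ of positive finite measure and $\Ns_\Sigma(N)$ pairwise disjoint sets $T_v$, with associated integers $0\le r_v<nN$, such that
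\[
|T_v|\ge2^{r_v-n}|E|\qquad\text{and}\qquad\M_\cR\chi_E\ge2^{-r_v}\ \text{ on }T_v.
\]
Furthermore, for each integer $m\ge0$ there is $E'\subseteq E$ with $|E'|=2^{-m}|E|$ and $\M_\cR\chi_{E'}\ge2^{-r_v-m}$ on every $T_v$.
\end{lemma}

\begin{proof}
Choose a grid $\gamma$ of order $N$ with $\#\gamma(\Sigma)=\Ns_\Sigma(N)$. Let
\[
D_i\coloneqq\{j\in\Z:\gamma_i(j)<\gamma_i(j+1)\},
\]
a set with fewer than $N$ elements. Relabeling the cells, we may assume that $\gamma_i(a)=1+\#\{j\in D_i:j<a\}$. For each $v\in\gamma(\Sigma)$ choose $a^v\in\Sigma$ with $\gamma(a^v)=v$. Let $H$ be an integer larger than all the $a_i^v$ and all elements of the sets $D_i$.

By the digit of $t$ in position $j$ we mean the coefficient of $2^j$ in its binary expansion. Let $E_i$ be the set of $t\in[0,2^H)$ whose digits in the positions of $D_i$ vanish, and put $T_i(0)\coloneqq E_i$. For $1\le r\le\#D_i$, let $T_i(r)$ be the set of $t\in[0,2^H)$ with digit $1$ in the $r$-th lowest position of $D_i$ and digit $0$ in all higher positions of $D_i$. The sets $T_i(r)$ are disjoint and $|T_i(r)|\ge2^{r-1}|E_i|$.

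A dyadic interval of length $2^a$ fixes the digits in positions $j\ge a$ and leaves the others free. So if such an interval meets $T_i(r)$, where $a\le H$ and $\gamma_i(a)=r+1$, then $E_i$ has density $2^{-r}$ in it. Put
\[
E\coloneqq\prod_iE_i,\qquad T_v\coloneqq\prod_iT_i(v_i-1),\qquad r_v\coloneqq\sum_i(v_i-1).
\]
Using the dyadic rectangles of shape $a^v$ we obtain the first assertion. To get $E'$, require $m$ further digits of the first coordinate to vanish, in positions below $D_1$ and below all the $a_1^v$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{t.general}]
For (i), apply the lemma with a given $N$. Some value $r$ is taken by at least $\Ns_\Sigma(N)/(nN)$ of the $r_v$. With $m\coloneqq nN-r$ we get
\[
\big|\{\M_\cR\chi_{E'}\ge2^{-nN}\}\big|\ge\frac{\Ns_\Sigma(N)}{nN}\,2^{nN-n}|E'|.
\]
By \eqref{e.dy2}, $\Ct_\cB(2^{-nN-n-1})\gtrsim2^{nN}\Ns_\Sigma(N)/N$. If $\alpha\le2^{-2n-1}$, take the largest $N$ with $\alpha\le2^{-nN-n-1}$. Then $2^{nN}\eqsim1/\alpha$ and $N\eqsim L$, so the claim follows from Lemma~\ref{l.regular} and the monotonicity of $\Ct_\cB$. For larger $\alpha$ it suffices to note that $\Ct_\cB(\alpha)\ge1$, as one sees by taking $E\in\cB$.

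For (ii), take the largest $N$ with $2^{nN+n+1}\le u$, so that $N\eqsim1+\log u$. Let $f\coloneqq u\chi_E$. On $T_v$ we have $\M_\cR f\ge u2^{-r_v}\ge2^{n+1}$. Integrating \eqref{e.dy2} over $\lambda>2^n$ gives
\[
\int(\M_\cB f-1)_+\gtrsim\int(\M_\cR f-2^n)_+\ge\sum_vu2^{-r_v-1}|T_v|\gtrsim u\,\Ns_\Sigma(1+\log u)\,|E|.
\]

For (iii), take $N\coloneqq\lceil p'\rceil\le2p'$. Then $(p-1)r_v\le4n$, and by \eqref{e.dy2},
\[
\int(\M_\cB\chi_E)^p\gtrsim\sum_v2^{-pr_v}|T_v|\gtrsim\Ns_\Sigma(p')\,|E|.
\]
Hence $\|\M_\cB\|_{L^p\to L^p}\gtrsim\Ns_\Sigma(p')^{1/p}$. This is comparable to $\Ns_\Sigma(p')$, because $\Ns_\Sigma(p')^{1/p'}\le(2p')^{n/p'}\lesssim1$.
\end{proof}

The proofs of Theorems~\ref{t.zyg} and~\ref{t.general} are now complete.

\subsection{Algebraic families and antichains}
For algebraic sidelengths, the strong type counterpart of Zygmund's original prediction holds with any number of parameters and without monotonicity. The monomial case below consists of the multiparameter dilation groups considered by Ricci and Stein \cite{RS}.

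\begin{corollary}\label{c.alg}
Let $\cB$ consist of all rectangles in $\R^n$ with sidelengths $\phi_1(t),\ldots,\phi_n(t)$, where $t$ ranges over a nonempty subset of $(0,\infty)^k$ on which the $\phi_i$ are positive. Suppose that the $\phi_i$ are polynomials of degree at most $D$, or that they are monomials with real exponents, in which case we set $D=1$. Then, for $1<p\le2$,
\[
\|\M_\cB\|_{L^p\to L^p}\lesssim_{k,D}(p')^k
\quad\text{and}\quad
\int(\M_\cB f-1)_+\lesssim_{k,D}\int|f|(1+\log^+|f|)^k.
\]
\end{corollary}

\begin{proof}
Fix a grid of order $N$, with jump sets $D_i$ as in the proof of Lemma~\ref{l.example}. The cell of the rectangle with parameter $t$ is determined by the signs of the numbers $\phi_i(t)-2^j$, $j\in D_i$. There are fewer than $nN$ of these. In the monomial case the signs are those of affine functions of $(\log t_1,\ldots,\log t_k)$. By \cite{PR}, a family of $s\ge1$ real polynomials of degree at most $D$ on $\R^k$ realizes at most $C_{k,D}\,s^k$ sign vectors in $\{-,0,+\}^s$. Thus $\Ns_\Sigma(N)\lesssim_{k,D}N^k$, and Theorem~\ref{t.general} applies.
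\end{proof}

Our last application needs no translation invariance. It is motivated by the antichain approach of \cite{Rey2}.

\begin{corollary}\label{c.anti}
Let $n\ge2$ and let $\cR$ be a collection of dyadic rectangles in $\R^n$, none of which contains another. Then
\[
\|\M_\cR\|_{L^p\to L^p}\lesssim(p')^{n-1},\qquad1<p\le2.
\]
Suppose in addition that $\Omega\coloneqq\bigcup\cR$ has finite measure and that there are pairwise disjoint sets $E_R\subseteq R$ with $|E_R|\ge\eta|R|$, where $\eta>0$. Then $h\coloneqq\sum_{R\in\cR}\chi_R$ satisfies
\[
\int_\Omega\exp\big(c(\eta h)^{1/(n-1)}\big)\lesssim|\Omega|.
\]
\end{corollary}

\begin{proof}
Two dyadic rectangles with a common point and comparable shapes are nested, so each $\Sigma(y)$ is an antichain. If $\gamma(b)-\gamma(a)$ is a positive multiple of $(1,\ldots,1)$, then $a_i<b_i$ for all $i$. Hence $\gamma(\Sigma(y))$ meets each diagonal of $\{1,\ldots,N\}^n$ at most once, and $\Ns_\cR(N)\le nN^{n-1}$. The first assertion now follows from Proposition~\ref{p.strong}.

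For the second, let $q\ge2$ and $f\ge0$. Then
\[
\eta\int hf\le\sum_R|E_R|\av{f}_R\le\int_\Omega\M_\cR f\lesssim q^{n-1}|\Omega|^{1/q}\|f\|_{q'}.
\]
By duality, $\|\eta h\|_q\lesssim q^{n-1}|\Omega|^{1/q}$ for all $q\ge2$, and by H\"older's inequality the same holds for $0<q<2$ with $q^{n-1}$ replaced by $1$. Expanding the exponential in a power series finishes the proof.
\end{proof}

\begin{remark}
Corollary~\ref{c.alg} does not give the weak type estimate \eqref{e.k} for monotone algebraic families with $k\le n-2$ parameters. By Theorem~\ref{t.general}(i), that estimate holds whenever $\As_\Sigma(N)\lesssim N^{k-1}$. We do not know whether \eqref{e.k} holds for all such families.
\end{remark}

\end{document}
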